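\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\pp}{{\mathbb P}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\sh}{\mathcal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Elliptic tails and unequal fat points]{Elliptic tails and linear systems with unequal fat points in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Nagata--Biran conjecture for unequal multiplicities, in every dimension. If $L$ is an ample, globally generated line bundle on a smooth complex projective $n$-fold, and the real weights $m_i\geq 0$ do not exceed a constant depending only on $n$, then $L-\sum m_iE_i$ is nef on the blowup at very general points if and only if $\sum m_i^n\leq L^n$. The proof reduces the problem to the case of one fat point on a projective bundle over an elliptic curve.
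\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$ and $L$ an ample line bundle on $X$. We write $E_1,\dots,E_r$ for the exceptional divisors of the blowup of $X$ at $r$ \emph{very general} points, and keep the notation $L$ for the pullback.

A fat point of multiplicity $m$ has length about $m^n/n!$, and $kL$ has about $k^nL^n/n!$ sections. The expected dimension of the system of divisors in $|kL|$ with multiplicities $km_1,\dots,km_r$ is therefore governed by
\[
\Big(L-\sum m_iE_i\Big)^n=L^n-\sum m_i^n .
\]
The asymptotic form of the interpolation problem asks whether $L-\sum m_iE_i$ is nef as soon as this number is nonnegative. Some bound on the weights is needed: on $\pp^n$, the line through two points forces $m_1+m_2\leq1$. Our main result is that a bound depending only on the dimension is enough.

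\begin{thm}\label{main}
For every $n\geq2$ there is a constant $c_n>0$ with the following property. Let $L$ be an ample and globally generated line bundle on a smooth complex projective $n$-fold $X$. On the blowup of $X$ at any number $r$ of very general points, and for all real $m_1,\dots,m_r\in[0,c_n]$,
\[
L-\sum_{i=1}^r m_iE_i\ \text{ is nef}\quad\Longleftrightarrow\quad \sum_{i=1}^r m_i^n\leq L^n .
\]
\end{thm}

For an arbitrary ample $L$, the same holds with $c_n/q$ in place of $c_n$, where $qL$ is globally generated. Below are the consequences for linear systems and for projective space.

\begin{cor}\label{maincor}
Let $(X,L)$ be as in Theorem \ref{main}, and let $k,m_1,\dots,m_r$ be positive integers with $m_i+n-1\leq c_nk$ for all $i$.

(a) If $\sum m_i^n>k^nL^n$, no divisor in $|kL|$ has multiplicities at least $m_1,\dots,m_r$ at $r$ general points.

(b) If $\sum(m_i+n-1)^n<k^nL^n$, general fat points of multiplicities $m_1,\dots,m_r$ impose independent conditions on $|K_X+kL|$.

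(c) For $r>c_n^{-n}$, the boundary of the nef cone of the blowup of $\pp^n$ at $r$ very general points contains a nonempty open piece of the Fermat hypersurface $\{D^n=0\}$.
\end{cor}

The case $m_1=\dots=m_r$ of Theorem \ref{main} is the qualitative Nagata--Biran--Szemberg conjecture. It was recently proved by OpenAI \cite{O2,O3}, along with Nagata's conjecture itself \cite{O1}; see \cite{Br,It2,LU,Te} for expositions and explicit thresholds. Those theorems locate one ray on the boundary of the nef cone for each $r$, whereas Theorem \ref{main} gives an $(r-1)$-parameter family of rays. We know of no earlier statement of this kind in dimension $n\geq3$, which is our main concern. The theorem of Alexander and Hirschowitz \cite{AH} allows unequal multiplicities, but it fixes a bound on them before letting $k$ grow. The symplectic counterpart of Theorem \ref{main} is known as strong packing stability, cf.\ \cite{Bi,BHO,O4}. Note that Theorem \ref{main} is asymptotic. It does not give exact dimensions in the range between (a) and (b), and it does not prove the SHGH conjecture.

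Our starting point was Zahariuc's paper \cite{Za}, in which each fat point is sent to its own ruled surface over an elliptic curve, so that the case of one point implies the general case. We follow the same plan. For one point, we use the observation of \cite{O1,Te} that the degeneration of an elliptic curve shears a Newton polytope by an arbitrary real amount, together with the compression of polytopes used in \cite{O2,O3}. The difficulty is that every point needs its own shear, and the natural degenerations of $X$ have fewer elliptic tails than there are points. We therefore use each tail many times. Two tails suffice for any number of points whose multiplicities decrease fast enough (Proposition \ref{sparse}). A curve of genus $O(N)$ suffices for $N^2$ points of nearly equal multiplicities (Proposition \ref{group}). This second statement is the main step, and Atiyah bundles supply the real parameters it needs.

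Several other ideas are borrowed. Degenerating the ambient variety and cutting polytopes are standard \cite{CM,Du,It1}. Splitting a fat point by letting it approach a divisor at a chosen speed is a form of the differential Horace method \cite{AH,Ev}.

\section{Degenerations of linear systems}

In this section, we fix the language and record the degenerations used later. Throughout, $d=n-1$, $z^+=\max(z,0)$, and the volume of a polytope in $\rr^n$ is $n!$ times its Lebesgue measure.

\subsection{Balls and wedges}
A \emph{system} of volume $v$ is a sequence $W=(W_k)$ of spaces of rational functions on an $n$-fold, with $\dim W_k=vk^n/n!+o(k^n)$. A polytope $P$ will stand for the system spanned by the Laurent monomials with exponents in $kP$.

Let $x,z_1,\dots,z_d$ be local coordinates at a smooth point. The \emph{wedge} of radius $m$ and thickness $\lambda\in(0,1]$ along the hypersurface $x=0$ is the condition that an element of $W_k$ involve only monomials $x^jz^b$ with
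\[
j\geq\lambda(km-|b|).
\]
It depends only on the point and the hypersurface, and its volume is $\lambda m^n$. A wedge of thickness $1$ is a \emph{ball}: it asks for multiplicity at least $km$. A wedge along a facet of a rational polytope is a wedge at a general point of the corresponding toric divisor.

A finite collection of balls and wedges \emph{fills} $W$ if its total volume is that of $W$, and the subspace of $W_k$ which it defines has dimension $o(k^n)$. We write $W\succ\sum W^{(i)}$ if the volumes add up, and the union of any collections filling the $W^{(i)}$ fills $W$.

Two conventions will be in force. First, the points and the other data always vary in an irreducible family, and our assertions concern a very general member. By semicontinuity, it suffices to bound the dimension for each $k$ at one member, which may depend on $k$. In particular, once a problem has been broken into pieces, each piece may be specialized in its own way. Second, we suppress rounding. A bounded change in $k$, in a multiplicity or in a pole order changes our dimensions by $O(k^d)$, as does a twist by a line bundle of degree $0$ on a base curve. Thus we may take $k$ divisible, and we may rescale all lengths by a common factor.

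\begin{lem}\label{cut}
(a) Let $W_k=\bigoplus_{a\in kP}W_{k,a}\,y^a$, where $P$ is a polytope and the $W_{k,a}$ are spaces of functions on a curve or a point. Let $P_i$ be the domains of linearity of a convex piecewise linear function $\psi$ on $P$. Then $W\succ\sum W|_{P_i}$. Wedges along a fiber over the curve, or along a facet of $P$, keep that position.

(b) Assume moreover that $W=P$, and that $P$ and $\psi$ are rational. Then two wedges of radius $m$ and thicknesses $\lambda$ and $1-\lambda$, along the two sides of a common facet of $P_i$ and $P_{i'}$, may be replaced in $P$ by one ball of radius $m$.

(c) In a collection which fills a system, a ball of radius $R$ may be replaced by any collection of balls which fills the standard simplex of size $R$.
\end{lem}

\begin{proof}
(a) Write $f=\sum t^{k\psi(a/k)}f_ay^a$. If $\psi=\langle v_i,\cdot\rangle+\beta_i$ on $P_i$, then $t^{-k\beta_i}f(t^{-v_i}y)$ tends to $\sum_{a\in kP_i}f_ay^a$ as $t\to0$. Impose the conditions of the $i$th collection on $f(t^{-v_i}y)$, and take a limit of the spaces of solutions $(f_a)$ in the Grassmannian. This limit injects into the sum of the spaces of solutions for the $W|_{P_i}$.

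(b) After moving $\lambda$ by at most $1/k$, we may assume it is rational and work over Puiseux series in $t$. Choose torus coordinates $(x,z)$ and normalize $\psi$ so that it equals $0$ on $P_i$ and $-j$ on $P_{i'}$, where $j$ is the exponent of $x$. Put the ball at $(t^{1-\lambda},z_0)$. The coefficient of $(z-z_0)^b$ in a solution is a Laurent polynomial $\sum c_jx^j$ with $\ord_tc_j\geq\max(0,-j)$. It has a root of multiplicity at least $\mu=km-|b|$ at $t^{1-\lambda}$. Suppose its reduction modulo $t$ is nonzero, with lowest exponent $j_0$. The concave function $w(u)=\min_j(\ord_tc_j+ju)$ vanishes at $0$, has initial slope $j_0$, and its slope drops by at least $\mu$ at $1-\lambda$. Hence $0\leq w(1)\leq j_0-\lambda\mu$. This is the wedge condition on $P_i$, and the other side is symmetric.

(c) Let $W'_k$ be the subspace defined by the other conditions. Rescaling coordinates at the center of the ball degenerates $W'_k$ to the span of its lowest order forms. Up to codimension $o(k^n)$, this span consists of polynomials of degree less than $kR$.
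\end{proof}

\subsection{Parabolic bundles}
A \emph{parabolic bundle} on a smooth curve $B$ is a vector bundle $V$ with a local frame $(e_i)$ and real weights $\alpha=(\alpha_i)$ at each of finitely many points. Its degree is the ordinary degree plus the sum of the weights. We denote by $S^kV$ the sheaf of rational sections $\sum f_ae^a$ of $\mathrm{Sym}^kV$ which satisfy $\ord f_a\geq-\alpha\cdot a$ at the parabolic points and are regular elsewhere. If the weights at a point differ by less than $1$, then $S^kV$ depends only on the flag in the fiber spanned by the $e_i$ in order of decreasing weight.

Suppose we are given two parabolic points, on one curve or on two, with local coordinates $x,x'$, frames $e,e'$ and opposite weights $\alpha,-\alpha$. For small $t>0$, the identifications
\[
xx'=t,\qquad e_i=t^{\alpha_i}e'_i
\]
produce a smooth curve $B_t$ with a parabolic bundle $V_t$, on which these two parabolic points have disappeared. We call this \emph{gluing}. Gluing two hyperelliptic curves at Weierstrass points, in coordinates which are odd for the involutions, gives a hyperelliptic curve. Here an elliptic curve counts as hyperelliptic.

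\begin{lem}\label{glue}
As $t\to0$, any subspaces of $H^0(S^kV_t)$ of constant dimension have a subsequential limit of the same dimension in $H^0(S^kV)$, taken over the unglued curve. The convergence is locally uniform away from the node, so conditions imposed there pass to the limit.
\end{lem}

\begin{proof}
Use the $L^2$ norm on the circles $|x|=1$ and $|x'|=1$. On the neck,
\[
c\,x^je^a=c\,t^{j+\alpha\cdot a}x'^{-j}e'^a .
\]
For sections of norm one, both coefficients are bounded. By the maximum principle the sections are then locally bounded away from the node, so orthonormal bases subconverge to orthonormal sets. The same bounds show that only terms with $j\geq-\alpha\cdot a$ survive on the first branch, and only terms with $-j\geq\alpha\cdot a$ on the second.
\end{proof}

We will use the following consequence to lift sections. Suppose $V_1$ and $V_2$, on two different curves, are glued at their only parabolic points $z_1,z_2$, with $0<\alpha_i<1$. Then
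\begin{equation}\label{lift}
H^1(V_1)=H^1(V_2(-z_2))=0\ \Longrightarrow\ \lim H^0(V_t)=H^0(V_1)\oplus H^0(V_2(-z_2)),
\end{equation}
and $H^1(V_t)=0$ for small $t$. Indeed, the right hand side has dimension $\chi(V_t)$.

\begin{lem}\label{special}
Let $V$ and $Q$ be vector bundles of ranks $n$ and $d$ on a curve of genus $g$, each with a full flag at a point $z$. Assume $\mu_{\min}(V)\geq\mu_{\max}(Q)+2g+1$. Then $V$ specializes to $(\det V\otimes\det Q^{-1})\oplus Q$, and its flag to the flag of $Q_z$.
\end{lem}

\begin{proof}
The bundle $\sh Hom(Q,V)(-z)$ is globally generated and has no $H^1$. Noninjective $n\times d$ matrices have codimension $2$, so there is a subbundle embedding $Q\to V$ which respects the flags. Now scale the extension class to zero.
\end{proof}

\subsection{Scrolls}
Let $(B,\infty)$ be a pointed curve, $H>0$ and $\delta=(\delta_0,\dots,\delta_d)\in\rr_{\geq0}^n$. The \emph{scroll} $\Sigma_H(B,\delta)$ of height $H$ is the system
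\[
\bigoplus_{a\in\zz_{\geq0}^d,\ |a|\leq kH}H^0\big(B,\delta_k(a)\,\infty\big)\,y^a,\qquad \delta_k(a)=k\delta_0-\sum_{j=1}^d\frac{\delta_0-\delta_j}{H}a_j .
\]
Its volume is $H^d|\delta|$, where $|\delta|=\sum\delta_i$. Unless another base is named, $B=\pp^1$, and we write $\Sigma_H(\delta)$. The scroll is \emph{$\eta$-regular} if $\delta_j\geq\eta|\delta|$ and $\delta_0-\delta_j\geq\eta|\delta|$ for all $j\geq1$.

\begin{lem}\label{tails}
(a) Let $W_k=\bigoplus_{|a|\leq kH}H^0(B,M_{k,a})y^a$ and $z\in B$. Let $W'$ be defined by the line bundles $M_{k,a}(-\delta_k(a)z)$, whose degrees we assume bounded below. Then $W\succ W'+\Sigma_H(\delta)$. Wedges along one fiber of the scroll come from wedges along the fiber over $z$. Also, $\Sigma_H(\delta+\delta')\succ\Sigma_H(\delta)+\Sigma_H(\delta')$.

(b) Let $E$ be a general elliptic curve, $z,z'\in E$ points whose difference has order two, and $\sh N_1,\dots,\sh N_d\in\mathrm{Pic}^0(E)$ general. Let $\beta,\beta'$ be functions on a polytope $U\subset\rr^d$ whose sum is concave, piecewise linear and nonnegative. Then, for every $s\in\rr^d$,
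\[
\bigoplus_{a\in kU}H^0\big(E,\sh N^a(k\beta(\tfrac ak)z+k\beta'(\tfrac ak)z')\big)y^a\ \succ\ \{(\xi,a)\in\rr\times U:\ 0\leq \xi-s\cdot a\leq(\beta+\beta')(a)\}.
\]
\end{lem}

\begin{proof}
We apply Lemma \ref{glue}, with exponent $1$, to the direct sum of the line bundles involved.

(a) Glue at $z$ a copy of $\pp^1$ carrying the trivial bundle. This changes neither $B$ nor the line bundles. For the last assertion, let $z\to\infty$ in $W'$.

(b) Glue the points $0$ and $\infty$ of $\pp^1$, with weights $-s\cdot a$ and $s\cdot a$, and take $z'=-z$. Then let $z\to\infty$. The summand indexed by $a$ tends to the span of the monomials $x^\xi$ with $0\leq\xi-s\cdot a\leq k(\beta+\beta')(a/k)$.
\end{proof}

We refer to (b) by saying that an elliptic tail provides an arbitrary \emph{shear}.

\begin{lem}\label{rescale}
Let $B$ be the smooth complete curve $y^q=P(x)$, where $P$ is squarefree of degree prime to $q$. If $q(\delta_0-\delta_j)\geq H\deg P$ for all $j\geq1$, then $\Sigma_H(\delta)\succ\Sigma_{H/q}(B,q^d\delta)$. Wedges along one general fiber come from wedges along one fiber.
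\end{lem}

\begin{proof}
We treat one variable $y_j$ at a time, allowing different heights $H_i$ in the meantime. We use $y^q=x$ in the first $d-1$ steps and $B$ in the last. Put $\sigma_i=(\delta_0-\delta_i)/H_i$. The system consists of the polynomials whose monomials $x^\xi y^a$ satisfy
\[
\sum a_i/H_i\leq k,\qquad \xi+\sum\sigma_ia_i\leq k\delta_0 .
\]
For $f=y_j^q-P(x)$, these two weighted degrees are $q/H_j$ and $q\sigma_j$. Write a member of the system as $f^bg$ with $f\nmid g$. On $B$, the functions $x$ and $y_j$ have poles of orders $q$ and $\deg P\leq q\sigma_j$. So the coefficient of $\prod_{i\neq j}y_i^{a_i}$ in $g|_{f=0}$ has a pole of order at most
\[
q\Big(k\delta_0-q\sigma_jb-\sum_{i\neq j}\sigma_ia_i\Big),\qquad\text{and}\qquad \frac{qb}{H_j}+\sum_{i\neq j}\frac{a_i}{H_i}\leq k.
\]
Hence the degeneration $f=ty'_j$ to the normal cone of $f=0$ replaces $H_j$ by $H_j/q$ and $\delta$ by $q\delta$. It does not change the coordinate $x$.
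\end{proof}

\section{The case of scrolls}

In this section, we fill systems over curves, first by one fat point, then by points of quickly decreasing radii, and finally by many points of nearly equal radii.

\subsection{One fat point}
A \emph{chord of length $m$} of a polytope is a segment $[p,p+mu]$ which is contained in it and meets every facet, where $u$ is a primitive lattice vector. The next two lemmas hold in any dimension.

\begin{lem}\label{chord}
Let $P\subset\rr^n$ be a polytope of volume $\lambda m^n$, with $\lambda\leq1$. Assume that $P$ has a chord of length $m$, that its projection along this chord has one too, and so on, $d$ times in all. Let $\chi_1,\dots,\chi_d$ be characters lifting the directions of these chords. Then $P$ is filled by a wedge of radius $m$ and thickness $\lambda$ at the identity, along any hypersurface transverse to the curve $\chi_1=\dots=\chi_d=1$.
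\end{lem}

\begin{proof}
Every facet contains an endpoint of the chord. Comparing facet inequalities, we get
\[
P\cap(P-tu)=\tfrac tm\,p+(1-\tfrac tm)P\qquad(0\leq t\leq m),
\]
and the intersection is empty for $t>m$. So $\vol P=m\vol\bar P$, where $\bar P$ is the projection, and the last projection is a segment of length $\lambda m$. Moreover, if $(\chi_1-1)^bg$ is supported in a translate of $kP$, then $g|_{\chi_1=1}$ is supported in a translate of $(k-b/m)\bar P$.

Let $x$ be an equation of the hypersurface. By induction, in the coordinates $(\chi_1-1,\dots,\chi_d-1,x)$, the lexicographically first exponent $(b,j)$ of any member of the system satisfies $j\leq\lambda(km-|b|)$. The wedge condition forces equality, which leaves $O(k^d)$ possible exponents.
\end{proof}

Let $\ee_0$ be the exponent of the base coordinate $x$, and $\ee_j$ that of $y_j$. Independent vectors $v_1,\dots,v_d$ have \emph{lengths} $l_1,\dots,l_d$ if, for each $j$, the vector $v_j$ is $l_j$ times a primitive lattice vector modulo the span of the previous ones.

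\begin{lem}\label{simplex}
Let $\ee_0,v_1,\dots,v_d$ be a basis of $\rr^n$, where the $v_j$ have lengths $l_j\geq m$. Let $h_0>0$ and $h_j=h_{j-1}l_j/m$. Then the simplex with vertices
\[
0,\quad h_0\ee_0,\quad v_1+h_1\ee_0,\ \dots,\ v_d+h_d\ee_0
\]
has $d$ successive chords of length $m$, and the fiber $x=1$ is transverse to the resulting curve.
\end{lem}

\begin{proof}
The segment from $h_0\ee_0$ to $\frac{h_0}{h_1}(v_1+h_1\ee_0)$ is a chord of length $m$, parallel to $v_1$. The projection has vertices $0$, $h_1\ee_0$ and $v_j+h_j\ee_0$ for $j\geq2$, so we may repeat the argument. The image of $\ee_0$ is never zero, which gives the transversality.
\end{proof}

For $v>0$, let $\sh K(v)$ be the \emph{cone}
\[
\bigoplus_{a\in\zz_{\geq0}^d,\ |a|\leq k}H^0\big(B,\sh N^a(va_1\infty)\big)\,y^a,
\]
where $B$ is a general curve of genus two, $\infty$ is a Weierstrass point and the $\sh N_j\in\mathrm{Pic}^0(B)$ are general. Its volume is $v$.

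\begin{cor}\label{onepoint}
The cone $\sh K(v)$ is filled by any wedge of radius $m\leq1$ and volume $v$ along a general fiber. The same holds for the part of $\sh K(v)$ over any simplex which has $\ee_1$ as a vertex and its other vertices in $\{a_1=0\}$, if the edges at $\ee_1$ have lengths at least $m$ in some order and the wedge has the volume of this part.
\end{cor}

\begin{proof}
Degenerate $B$ to two elliptic curves, with zero weights at the node. The one not containing $\infty$ contributes $O(k^d)$. On the other, choose the shear which produces the simplex of Lemma \ref{simplex}.
\end{proof}

\subsection{Sparse collections}
Balls of radii $m_1\geq\dots\geq m_r$ are \emph{$\Lambda$-sparse} if $\sum_{j\geq i}m_j^n\leq\Lambda m_i^n$ for all $i$. The $d$ wedges in the next statement serve to meet $d$ divisibility conditions for the first ball.

\begin{prop}\label{sparse}
For each $\Lambda\geq1$ there is $c'>0$ with the following property. Given $\Lambda$-sparse balls of radii $m_1\geq\dots\geq m_r$ and numbers $\rho_1,\dots,\rho_d\in[m_1,c']$, there are $v\leq1$ and wedges of radii $\rho_1,\dots,\rho_d$, along one general fiber, which together with the balls fill $\sh K(v)$.
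\end{prop}

\begin{proof}
\emph{Step 1: the parameters.} Put $v_i=\sum_{j\geq i}m_j^n$, $t_i=(v_i/v_1)^{1/n}$ and $\zeta=1/(10n^2\Lambda)$. Then $t_{i+1}\leq(1-\frac1{n\Lambda})t_i$ and $m_i\leq\Lambda^{1/n}c't_i$. Set $b'_{r+1}=0$. Working down from $i=r$, choose $b'_i$ and $c_i$ within $m_i$ of $(1-\zeta)t_i$, such that
\begin{equation}\label{divisible}
b'_i-b'_{i+1}\in m_i\zz,\qquad c_i\in m_i\zz .
\end{equation}
Define $v$ and the $b_i$ by $b_1=1$ and $vb_ib'_ic_i^{d-1}=v_i$. The ratios $b_i/t_i$ tend to $1$ uniformly as $c'\to0$. So for small $c'$ we have $b_i>b'_i>b_{i+1}$, $c_i>c_{i+1}$ and $v\leq1$. We also have $v-v_1\leq2d\zeta v_1\leq m_1^n$, and $c_1$, $1-c_1$ and $1-b'_1$ all exceed $c'$.

\emph{Step 2: the first $d-1$ wedges.} In the simplex of exponents $a$, replace the vertices $\ee_2,\dots,\ee_d$ by $c_1\ee_2,\dots,c_1\ee_d$, one at a time. Each replacement cuts off a simplex whose edges at $\ee_1$ have lengths $1$, $1-c_1$, and then $1$ or $c_1$. The part of $\sh K(v)$ over it has volume at most $m_1^n$. By Lemma \ref{cut} and Corollary \ref{onepoint}, these parts can be filled by wedges of radii $\rho_2,\dots,\rho_d$. Let $U$ be the simplex that remains.

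\emph{Step 3: two tails.} On $U$, define for $1\leq i\leq r$
\[
\ell_i=\frac{vb_ib'_i}{b_i-b'_i}\Big(1-\frac{a_1}{b_i}-\sum_{j\geq2}\frac{a_j}{c_i}\Big),\qquad \ell'_i=\ell_i-va_1,\qquad \tau_i=\ell_i^+-(\ell'_i)^+ ,
\]
and put $\tau_0=va_1$, $\tau_{r+1}=0$. For $1\leq i\leq r$, the region under the graph of $\tau_i$ is a simplex of volume $v_i$. The hyperplane $\ell'_i=0$ has intercepts $b'_i,c_i,\dots,c_i$, so the zero sets of $\ell_1,\ell'_1,\ell_2,\ell'_2,\dots$ are nested in this order. Consider the convex functions
\[
\psi_1=\sum_{i\text{ odd}}\ell_i^++\sum_{i\text{ even}}(\ell'_i)^+,\qquad \psi_0=\sum_{i\text{ even}}\ell_i^++\sum_{i\text{ odd}}(\ell'_i)^+ .
\]
Then $\psi_1-\psi_0=\sum_{i\text{ odd}}(\tau_i-\tau_{i+1})$. For $0\leq i\leq r$, the support $U_i$ of $\tau_i-\tau_{i+1}$ is a domain of linearity of $\psi_{i\bmod2}$.

Glue $B$ from general elliptic curves $T_0\ni\infty$ and $T_1$. On $T_\nu$, multiply the frame of the summand indexed by $a$ by $t^{k\psi_\nu(a/k)}$. In these frames, the weight at the node is $k(\psi_1-\psi_0)(a/k)$ on $T_1$. Apply Lemma \ref{glue}, placing the points on $T_\nu$ as in the proof of Lemma \ref{cut}(a) for $\psi_\nu$. Apart from pieces of volume zero, we obtain one system over $U_i$ for each $0\leq i\leq r$. It is of the type in Lemma \ref{tails}(b), with $\beta+\beta'=\tau_i-\tau_{i+1}$. Each of these systems may now be sheared independently.

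\emph{Step 4: the pieces.} The function $\tau_0-\tau_1$ is affine on the simplex $U_0$ and vanishes at all vertices but $\ee_1$. The edges at $\ee_1$ have lengths $1-b'_1,c_1,\dots,c_1$. By Lemmas \ref{chord} and \ref{simplex}, this piece is filled by a wedge of radius $\rho_1$.

For $i\geq1$, the unsheared polytope is $0\leq\xi\leq\min(va_1,\ell_i,-\ell'_{i+1})$, the last term being omitted if $i=r$. It has volume $m_i^n$, and it is the part of a simplicial cone between two hyperplanes. The rays of this cone are the $a_1$-axis $R$, the ray $R'$ given by $\xi=va_1$ in the $(\xi,a_1)$-plane, and the $a_j$-axes for $j\geq2$. Each ray carries an inner and an outer vertex, the inner ones being at the origin if $i=r$. In such a polytope, the segment from the inner vertex on one ray to the outer vertex on another meets every facet. Projecting along it merges the two rays and gives a polytope of the same kind.

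Start with the segment from the inner vertex on $R$ to the outer vertex on $R'$. Its $a_1$-component is $b'_i-b'_{i+1}=qm_i$, with $q\in\zz$ by (\ref{divisible}). Choose the shear $s_1$ so that the segment becomes $m_i(\ee_0+q\ee_1)$. It is then a chord of length $m_i$, and the merged ray is parallel to the image of $\ee_0$. Next, join the inner vertex on the merged ray to the outer vertex on the $a_2$-ray. The $a_2$-component is $c_i\in m_i\zz$, so a suitable $s_2$ makes this a chord of length $m_i$. Continuing in this way, we find by Lemma \ref{chord} that the $i$th ball fills the $i$th piece.
\end{proof}

\subsection{Tubes}
Let $V$ be a parabolic bundle of rank $p+1$. A \emph{tube} of radius $\epsilon\in(0,1]$ is given by a nonparabolic point $x_0$ and a nonzero vector $\ell\in V_{x_0}$. It is the condition $f\in(\ell,x-x_0)^{\lceil k\epsilon\rceil}$ on sections of $S^kV$. Tubes of radii $\epsilon_i$ over distinct points define a subsheaf $\sh E_k\subset S^kV$ of slope $k\mu+O(1)$, where
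\[
\mu=\frac{\deg V}{p+1}-\sum_i\omega_p(\epsilon_i),\qquad \omega_p(\epsilon)=\int_0^\epsilon\big(1-(1-t)^p\big)\,dt .
\]
We say that $V$ with its tubes is \emph{balanced} if $\mu_{\max}(\sh E_k)\leq k\mu+o(k)$. This property is unaffected by adding a constant to the weights at a point.

Tubes arise from balls by elementary transformations. Suppose that the center of a ball of radius $1-\epsilon$ is $x=e_1=\dots=e_p=0$, and let $V'\subset V$ have the frame $\ell=xe_0,e_1,\dots,e_p$. The ball condition reads $\ord f_a\geq(a_0-k\epsilon)^+$. In the frame of $V'$, it says that the coefficient has order at least $(k\epsilon-a_0)^+-k\epsilon$. Therefore
\begin{equation}\label{flip}
(S^kV\text{ with the ball})=(S^kV'\text{ with the tube of radius }\epsilon\text{ along }\ell)\otimes\sh O(k\epsilon x_0).
\end{equation}

\begin{lem}\label{balanced}
(a) If $\mu=0$, being balanced is equivalent to $h^0(\sh E_k)=o(k^{p+1})$.

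(b) If an irreducible family contains the gluings of two balanced bundles on two different curves, then its very general member is balanced.

(c) A stable parabolic bundle without tubes is balanced.
\end{lem}

\begin{proof}
(a) One direction follows from $h^0\leq\mathrm{rank}\cdot(\mu_{\max}+1)^+$. Conversely, if $\mu_{\max}(\sh E_k)$ exceeds the genus for some $k$, then $\sh E_k(-z)$ has a section $f\neq0$. The subspaces $f^lH^0(\sh E_l(lz))\subset H^0(\sh E_{(k+1)l})$ have dimension of order $l^{p+1}$ by Riemann--Roch.

(b) Add constants to the weights so that $\mu=0$ on both curves, and use (a) and Lemma \ref{glue}.

(c) Stability is open in the weights, and a small change of the weights changes $\mu_{\max}(\sh E_k)/k$ only a little. So we may assume that they are rational. Then $V$ corresponds to a semistable bundle on a ramified Galois cover \cite{MS}. Tensor products and symmetric powers of semistable bundles are semistable in characteristic $0$ \cite[6.4.14]{La}.
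\end{proof}

From now on, $B$ is a general hyperelliptic curve of genus $g$, and the only parabolic point is a Weierstrass point $\infty$.

\begin{lem}\label{split}
Let $V$ be a sum of $p+1$ general line bundles of degree $0$ on $B$, with weights $\gamma$ on the summands. Consider at most $g$ general tubes, one of which has radius exactly $1$. If $\gamma$ is close enough to $0$ and all radii are close enough to $1$, in terms of $p$ and $g$, then $V$ with these tubes is balanced.
\end{lem}

\begin{proof}
We may assume $p\geq1$. Degenerate $B$ to a chain of elliptic curves, with at most one tube on each. By choosing the weights at the nodes, we can give the summands on the components any degree vectors $w\in\rr^{p+1}$ with sum $\gamma$. On components without a tube, we take $w=0$. By Lemma \ref{tails}(b), a component with a tube is balanced if \emph{some} split parabolic bundle on $(\pp^1;0,\infty)$ with degree vector $w$ is balanced with a general tube of the same radius.

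To find such bundles, let $U$ be the trivial bundle on $\pp^1$ with basis $y_0,\dots,y_p$, weights $-s_i$ at $0$ and weights $s'_i$ at $\infty$. Assume $s_0<\dots<s_p<s_0+1$, and likewise for $s'$. The elementary transform at the point $x=1$, $y_0=\dots=y_p$ has the basis
\[
\ell_0=y_0-xy_p,\qquad \ell_i=y_i-y_{i-1}\quad(1\leq i\leq p),
\]
and the tube lies along $\sum\ell_i=(1-x)y_p$. The terms of least weight of $\ell_0,\dots,\ell_p$ are $y_0,\dots,y_p$ at $0$, and $-xy_p,-y_0,\dots,-y_{p-1}$ at $\infty$. So the $\ell_i$ split the transform as a parabolic bundle, with degree vector
\[
w=(s'_p-1-s_0,\ s'_0-s_1,\ \dots,\ s'_{p-1}-s_p).
\]
Let $w^*$ be the vector with all entries $-1/(p+1)$.

For radius $1$, take $s'=s$. Then $U$ is a sum of parabolic line bundles of degree $0$, and the ball in (\ref{flip}) is no condition. This realizes every $w$ with negative entries and sum $-1$.

For radius $1-m$, with $m>0$ small, use Lemma \ref{simplex} with $v_i=\frac i{p+1}\ee_0+\ee_i$ and $h_0=m^{p+1}$. It gives $s_i,s'_i=\frac i{p+1}+O(m)$ such that a ball of radius $m$ fills $U$. By (\ref{flip}), this realizes some $w=w^*+O(m)$.

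Use the first construction for one tube of radius $1$, and choose $w$ at or near $w^*$ for the others. The first $w$ is free in a neighborhood of $w^*$, so we can make the sum equal to $\gamma$ up to a constant vector. Constant vectors do not matter.
\end{proof}

\subsection{Nearly equal radii}
Fix an even integer $N\geq2$, and put $s_p=(4n^2)^pN$ and $s=s_d$.

\begin{defn}
A \emph{flagged datum} of rank $p+1\leq n$ and genus $g$ consists of:

$\bullet$ a hyperelliptic curve $(B,\infty)$ of genus $g$, and a reduced divisor $Z$ of degree $s$;

$\bullet$ a bundle $V$ with a full flag $V_0\subset\dots\subset V_p=V$ of subbundles, whose quotients $L_i=V_i/V_{i-1}$ have degree $0$, and a frame $e_i\in V_i$ at $\infty$;

$\bullet$ a line bundle $M$ of degree $2g+(p+1)s$, and a section $\phi$ of $V^\circ\otimes M$, where $V^\circ=\sum_iV_i(-iZ)$;

$\bullet$ points $x_1,\dots,x_r$, which carry tubes along the vectors $\phi(x_i)$.
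\end{defn}

The graded pieces of $V^\circ$ are $L_i(-iZ)$, so $H^1(V^\circ\otimes M(-Z))=0$. Since iterated extensions form an irreducible stack, so do flagged data. For weights $\gamma=(\gamma_0,\dots,\gamma_p)$ at $\infty$, let $\av_{[i,j]}\gamma$ be the average of $\gamma_i,\dots,\gamma_j$, and put
\[
\kappa_j(\gamma)=\av_{[j,p]}\gamma-\av_{[0,p]}\gamma\qquad(1\leq j\leq p).
\]

\begin{prop}\label{peel}
Let $\epsilon\to0$ along a sequence, and suppose that the radii of the tubes are $\epsilon_i=(1+o(1))\epsilon$ and that $\gamma=O(\epsilon)$. Then a very general flagged datum is balanced for small $\epsilon$ in each of the following cases:

(i) $r=0$, $g\geq s$ and $\kappa_j(\gamma)>0$ for all $j$;

(ii) for some integer $0\leq\nu\leq N$, we have $r\leq N(N-\nu)$, $g\geq s+pN-\nu$ and
\[
\kappa_j(\gamma)\geq\big(s_p-\nu+\tfrac12\big)\tfrac j{j+1}\,\epsilon\quad\text{for all }j.
\]
\end{prop}

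\begin{proof}
Let $\sh F$ be the Atiyah bundle of rank $p+1$ on an elliptic curve $T$. Its subbundles of degree $0$ form a full flag, and its other nonzero subbundles have negative degree \cite{At}. Give $\sh F$ small weights $\gamma$ and $-\gamma'$ at two Weierstrass points, in frames adapted to this flag. Then
\begin{equation}\label{atiyah}
\sh F\text{ is stable if }\kappa_j(\gamma)>\kappa_j(\gamma')\text{ for all }j.
\end{equation}
Gluing $\sh F$, with $\gamma'=0$, to a trivial bundle proves (i).

We prove (ii) by induction on $p$ and $r$. We may assume $p,r\geq1$, so that $\nu<N$. Let $\sigma=\min(r,s_p-\nu)$ and $\theta=\max(\epsilon_1,\dots,\epsilon_\sigma)$. Define weights $\gamma'$ by the equations $\mu_0=\dots=\mu_p=0$, where
\[
\mu_j=\theta\Big(\av_{[0,j]}\gamma'-\sum_{i\leq\sigma}\omega_j\big(\tfrac{\epsilon_i}\theta\big)\Big)+(1-\theta)\Big(\av_{[j,p]}\gamma'-\sum_{i>\sigma}\omega_{p-j}\big(\tfrac{\epsilon_i}{1-\theta}\big)\Big).
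\]
The matrix of this linear system tends to an invertible triangular matrix. Since $\omega_j(1)=\frac j{j+1}$ and $\omega_j(\epsilon)=O(\epsilon^2)$, the solution satisfies
\begin{equation}\label{newweights}
\av_{[j,p]}\gamma'=\big(\sigma\tfrac j{j+1}+o(1)\big)\epsilon .
\end{equation}

\emph{Step 1: it suffices to treat genus $g-1$ and weights $\gamma'$.} Suppose we have a balanced datum of that type. Glue $\sh F$ to it at its parabolic point, and extend $M$ by a line bundle of degree $2$ on $T$. By (\ref{atiyah}) and (\ref{newweights}), $\sh F$ is stable. The flags glue. Apply (\ref{lift}) to $V^\circ\otimes M$, with weights $\gamma'_i+\frac12$ at the node. It shows that $\phi$ is a limit of sections $\phi_t$ on the glued curves. These are flagged data of genus $g$ with weights $\gamma$, whose tubes converge to the given ones. Lemma \ref{balanced} completes this step.

So consider a very general datum of genus $g-1$ with weights $\gamma'$. For it,
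\[
\mu=\sum_j\binom pj\theta^j(1-\theta)^{p-j}\mu_j=0 .
\]
For the terms involving $\omega$, this is the binomial theorem under the integral sign. For the weights, it expresses the average of $\gamma'\cdot a$ over the simplex through its subdivision into the cells $\theta\Delta_{[0,j]}+(1-\theta)\Delta_{[j,p]}$, where $\Delta_I$ is the face with vertex set $I$. Thus we must show that $h^0(\sh E_k)=o(k^{p+1})$.

\emph{Step 2: the degeneration.} For $i\leq\sigma$, specialize $x_i$ to $z_i+u$ in a local coordinate, where $z_1,\dots,z_\sigma$ are distinct points of $Z$. We work over $\cc((u))$. Let $k_1=\lfloor k\theta\rfloor$ and $k_2=k-k_1$. For a section $f=\sum f_ae^a$, written in any frame adapted to the flag, put
\[
w_j(f)=\min_a\Big(\ord_uf_a+\sum_{i<j}(j-i)a_i\Big)-jk_1\qquad(0\leq j\leq p).
\]
This does not depend on the frame. It corresponds to the substitution $e_i=u^{(j-i)^+}y_i$, which degenerates $V$ to $L_0\oplus\dots\oplus L_{j-1}\oplus Q_j$, where $Q_j=V/V_{j-1}$.

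The sections of $\sh E_k$ with all $w_j\geq0$ form a lattice. Modulo $u$, it injects into the sum over $j$ of the spaces of initial forms of value $0$. For a monomial, $w_{j+1}-w_j=a_0+\dots+a_j-k_1$. So the $j$th initial form involves only exponents with
\[
a_0+\dots+a_{j-1}\leq k_1\leq a_0+\dots+a_j .
\]
Up to rounding at $\infty$, it is therefore a section of
\[
S^{k_1}A_j\otimes S^{k_2}Q_j,\qquad A_j=L_0\oplus\dots\oplus L_j .
\]

Now we follow the tubes in the chart $y_j=1$. For $i>\sigma$, the vector $\phi(x_i)$ tends to its image in $Q_j$. For $i\leq\sigma$, the definition of $V^\circ$ gives $\phi(x_i)=\sum_l(c_l+O(u))u^le_l$, so $u^{-j}\phi(x_i)$ tends to $\sum_{l\leq j}c_ly_l\in A_j$. Multiplicities can only increase in the limit. Hence, up to a bounded twist, the $j$th initial form is a section of $\sh A_j\otimes\sh Q_j$. Here $\sh A_j\subset S^{k_1}A_j$ is defined by $\sigma$ tubes of radii $\epsilon_i/\theta$, and $\sh Q_j\subset S^{k_2}Q_j$ by $r-\sigma$ tubes of radii $\epsilon_i/(1-\theta)$. The slope of this tensor product is $k\mu_j+O(1)=O(1)$. Since $\mu_{\max}$ is additive on tensor products, it remains to see that both factors are balanced.

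\emph{Step 3: the factors.} The $L_i$ and the $z_i$ are general. So are the coefficients $c_l$, because $H^1(V^\circ\otimes M(-Z))=0$. The radii $\epsilon_i/\theta$ tend to $1$, one of them equals $1$, and $\sigma\leq s\leq g-1$. Thus Lemma \ref{split} applies to $A_j$.

The image of $V^\circ$ in $Q_j$ is $Q_j^\circ(-jZ)$. So $Q_j$, $M(-jZ)$ and the image of $\phi$ form a flagged datum of rank $p-j+1$. Every such datum occurs, as one sees from direct sums, so ours is very general. If $j=p$ there is nothing to prove. Otherwise, by (\ref{newweights}), its weights have
\[
\kappa_l=\Big(\frac{\sigma l}{(j+1)(j+l+1)}+o(1)\Big)\epsilon\ \geq\ \Big(\frac{\sigma}{(j+1)^2}+o(1)\Big)\frac l{l+1}\,\epsilon .
\]
If $\sigma=r$, case (i) applies. If not, $\sigma=s_p-\nu\geq s_p/2\geq N$. For $j=0$ we then use (ii) with $\nu+1$ in place of $\nu$. For $j\geq1$ we use (ii) in lower rank with $\nu=0$, which is allowed because $\sigma/(j+1)^2\geq2s_{p-1}$ and $g-1\geq s+(p-1)N$.
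\end{proof}

The proposition accommodates $N^2$ tubes, although the genus and the degree of $M$ are only $O(N)$. This is what lets us find flagged data among the degenerations of a given scroll.

\begin{prop}\label{group}
Given $\eta>0$, let $N$ be large and then $\epsilon$ small. If $N^2/2\leq r\leq N^2$, any $r$ balls with radii $m_i\in[1-\epsilon-\epsilon^2,1-\epsilon]$ fill every $\eta$-regular scroll of height $2$ and of the same volume.
\end{prop}

\begin{proof}
Implied constants depend only on $n$ and $\eta$. Let $g=s+dN+2=O(N)$. The volume lies between $r-1$ and $r$, so Lemma \ref{rescale} applies with $q=2$ and $\deg P=2g+1$. We are reduced to an $\eta$-regular scroll $\Sigma_1(B,\delta)$. This is the system of the bundle $V_*=\bigoplus\sh O_B(\lfloor\delta_i\rfloor\infty)$ with weights $\delta_i-\lfloor\delta_i\rfloor$, and $\mu_{\min}(V_*)\geq\eta N^2/3$. In the rest of this proof, degrees of bundles are ordinary degrees.

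Let $V'$ be a very general bundle on $B$ of rank $n$ and degree $\deg V_*-r=O(1)$, with the same weights and a general flag at $\infty$. Give it tubes of radii $1-m_i$ along vectors $\phi(x_i)$, where $\phi\in H^0(V'\otimes M)$ and the $x_i$ are very general. We claim that it is balanced for a suitable $\deg M=O(N)$.

Indeed, Proposition \ref{peel} gives a balanced datum of genus $g-2$, with $\av_{[j,d]}\gamma=(s+1)\frac j{j+1}\epsilon$. On a curve of genus two, stable parabolic bundles exist for all degrees and weights \cite{MS}. Take one of degree $\deg V_*-r$, with the weights of $V_*$ at one Weierstrass point and $-\gamma$ at another, and glue it to the datum. Its underlying bundle has bounded slopes, so (\ref{lift}) lifts $\phi$ once $M$ is given a large constant degree on this tail. The data with $H^1(V'\otimes M)=0$ form an irreducible family, and the claim follows from Lemma \ref{balanced}.

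Now undo the elementary transformations: let $V\supset V'$ be generated near $x_i$ by $V'$ and $\phi/(x-x_i)$. By (\ref{flip}) and the equality of volumes, the sheaves $S^kV$ with the $r$ balls have $o(k^n)$ sections. There is an exact sequence
\[
0\longrightarrow M^{-1}\big(\textstyle\sum x_i\big)\longrightarrow V\longrightarrow Q\longrightarrow0,\qquad Q=V'/M^{-1}.
\]
As $V'$ is semistable, all slopes of $Q$ are $O(N)$, while the line bundle on the left has degree $r-O(N)$. So the sequence splits, and the splitting may be prescribed at $\infty$. We choose it so that $Q_\infty$ is the hyperplane of the parabolic flag. After twisting $V'$ by a line bundle of degree $0$, we also have $\det V=\det V_*$. By Lemma \ref{special}, $V$ is then a specialization of $V_*$ as a parabolic bundle.
\end{proof}

Fix such $N$ and $\epsilon$, with $\epsilon<1/n$, and put $\varrho=1-\epsilon^2/4$. We sort balls into \emph{classes} according to the interval $(\varrho^{j+1},\varrho^j]$ containing the radius, and call $\varrho^j$ the \emph{size} of the class. These intervals are rescaled along with all other lengths. A finite collection of balls is a \emph{$K$-string} if every nonempty class, say of size $\rho$, has at least $K$ members, and the balls of the smaller classes, if there are any, have total volume at least $K\rho^n$.

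\begin{cor}\label{string}
There are $C$ and $K_1$, depending on $\eta$, with the following property. A $K_1$-string whose largest class has size $\rho$ fills every $\eta$-regular scroll of the same volume $v$ whose height satisfies $C\rho\leq H\leq(\eta v)^{1/n}$.
\end{cor}

\begin{proof}
The upper bound on $H$ gives $\delta_0-\delta_j\geq H$. So Lemma \ref{rescale}, with $P=x$, divides the height by any integer and preserves regularity. We may thus assume $H\leq2C\rho$. By Lemma \ref{tails}(a), split $\delta$ proportionally into one part for the largest class and one for the rest. For large $K_1$, each nonempty part has volume at least $(2C\rho)^n/\eta$. The second part is handled by induction on the number of classes.

For the first part, if $C$ is large, there is an integer $q$ such that the radii in the class, measured in units of $H/2q$, lie in $[1-\epsilon-\epsilon^2,1-\epsilon]$. Divide the height by $q$. Divide the class into groups of between $N^2/2$ and $N^2$ balls, split the scroll proportionally, and apply Proposition \ref{group}.
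\end{proof}

\section{Proof of the main results}

In this section, we degenerate $X$ to copies of $\pp^n$, and $\pp^n$ to regular scrolls. The volumes of the pieces are rational, so we split a few balls between them to make the volumes match.

\subsection{Degeneration to scrolls}
On the standard simplex $\{x_i\geq0,\ x_0+\dots+x_n=1\}$, consider the convex function $\max_j\sum_{i\leq j}(x_i-\frac1{n+1})$. Its domains of linearity $P_0,\dots,P_n$ are the cyclic permutations of the Pitman--Stanley polytope \cite{PS}
\[
\Big\{x_0+\dots+x_j\leq\tfrac{j+1}{n+1}\text{ for all }j\Big\}=\frac1{n+1}\sum_{j=0}^n\Delta_{[j,n]} .
\]
Any two of them share a facet. Each is a smooth polytope of volume $1/(n+1)$ which has a segment as a Minkowski summand.

\begin{lem}\label{pieces}
There are $\eta=\eta(n)>0$ and arbitrarily small $H>0$ with the following property. Let $v_1,\dots,v_{n+4}>0$ have sum $1/(n+1)$, and choose a facet of $P_\nu$ for each $i$. Then $P_\nu\succ\sum\Sigma_i$, where $\Sigma_i$ is a $2\eta$-regular scroll of height $H$ and volume $v_i$. Wedges along one fiber of $\Sigma_i$ come from wedges along the $i$th facet.
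\end{lem}

\begin{proof}
Let $(Y,A)$ be the polarized toric variety of $P_\nu$. The segment defines a morphism $Y\to\pp^1$ with fiber $F$, and $A-\beta F$ is ample for $\beta=\frac1{2(n+1)}$. Write $A=HD+\beta F$ with $D$ very ample. Let $\Gamma$ be the intersection of $d$ general members of $|D|$.

A section of $kA$ vanishes along $\Gamma$ to order at most $kH$. To see this, restrict it to a general fiber, and intersect with $d-1$ general members of $|D|$ containing $\Gamma$. So degeneration to the normal cone of $\Gamma$ gives
\[
P_\nu\succ\bigoplus_{|a|\leq kH}H^0(\Gamma,kA-|a|D)\,y^a .
\]
These line bundles have degrees $\delta_k(a)$, where $\delta_j=\beta FD^d$ for $j\geq1$ and $\delta_0=\delta_j+HD^n$. We have $H^d|\delta|=A^n$. The ratios $\delta_j/|\delta|$ and $(\delta_0-\delta_j)/|\delta|$ are positive and independent of $H$, which determines $\eta$.

For small $H$, the curve $\Gamma$ meets each toric divisor transversally in at least $n+4$ points. Choose distinct points $z_i\in\Gamma$ on the chosen facets. Near $z_i$, the facet degenerates to the fiber over $z_i$. Apply Lemma \ref{tails}(a) at each $z_i$, with the vector $(n+1)v_i\delta$. What remains on $\Gamma$ has volume zero.
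\end{proof}

\begin{lem}\label{conelemma}
Let $\Sigma$ be a $2\eta$-regular scroll of height $2$, whose volume is large in terms of $n$ and $\eta$, and let $v\leq1$. Then $\Sigma\succ\sh K(v)+\Sigma'$, where $\Sigma'$ is an $\eta$-regular scroll of height $1$. Wedges along one general fiber of $\sh K(v)$ come from wedges along one fiber of $\Sigma$.
\end{lem}

\begin{proof}
By Lemma \ref{rescale} we pass to $\Sigma_1(B,\delta)$, with $B$ general of genus two. Apply Lemma \ref{special}, taking for $Q$ a sum of general line bundles of degree $\min\lfloor\delta_j\rfloor-5$ with a coordinate flag. We get a sum of parabolic line bundles. Of their degrees $\delta'_0,\dots,\delta'_d$, the last $d$ are $\min\delta_j+O(1)$. Split off the scroll with vector $\delta'-(v,0,\dots,0)$ at a point $z$, by Lemma \ref{tails}(a), and let $z\to\infty$. After renumbering the summands and twisting by a line bundle of degree $0$, what remains is $\sh K(v)$.
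\end{proof}

\subsection{The case of projective space}

\begin{prop}\label{projective}
There is $c=c(n)>0$ such that the standard simplex is filled by any collection of total volume $1$ which consists of balls and of at most two wedges along facets, all of radius at most $c$.
\end{prop}

\begin{proof}
We choose the constants in the following order. Take $\eta$ from Lemma \ref{pieces}, and then $\varrho$, $C$ and $K_1$ as in Corollary \ref{string}. Next take $H$ small as in Lemma \ref{pieces}, then $K$ large, then $\Lambda=3K\varrho^{-n}/(1-\varrho^n)+2$, and finally $c$ small.

\emph{Step 1.} We first treat a collection consisting of a $K$-string with class sizes at most $H/2C$, a $\Lambda$-sparse collection of balls, and at most two wedges along facets. We assume that the radii of the sparse balls and of the wedges, if there are any, are small in terms of $\Lambda$ and $H$.

Cut the simplex into $P_0,\dots,P_n$. Assign each given wedge to a piece adjacent to its facet. If there are at most $d$ sparse balls, regard them as wedges along a facet of $P_1$. Otherwise, let $\rho_1,\dots,\rho_d$ be the radii of the $d$ largest. Apply Proposition \ref{sparse} to the other sparse balls and to these radii, in units of $H/2$. By Lemma \ref{cut}(b), split the $d$ largest balls between $P_0$ and $P_1$, so that $P_0$ receives the wedges required by that proposition. These wedges and the other sparse balls will be called the \emph{sparse package}, and are assigned to $P_0$.

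Each piece still has volume at least $\frac1{2(n+1)}$ available. Divide every class of the string, except the largest, among the pieces in proportion to their available volumes, with an error of at most one ball per piece. If $\rho$ is the size of the largest class, the errors add up to at most $\rho^n/(1-\varrho^n)$ in each piece. Now line up the balls of the largest class, and cut this list so that every piece receives exactly its volume. This splits at most one ball between each pair of consecutive pieces, again by Lemma \ref{cut}(b). As $K$ is large, each piece receives at least a fixed fraction of each class.

Outside the sparse package, each piece now has at most $d+4=n+3$ wedges. Divide its contents into $n+4$ lots. Each lot receives a nearly equal share of each class of the string, and at most one wedge or else the sparse package. As $K$ is large, the share of the string in each lot is a $K_1$-string. Its volume is bounded below in terms of $n$.

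By Lemma \ref{pieces}, it suffices to show that each lot fills a $2\eta$-regular scroll of height $H$. As $H$ is small, Lemma \ref{conelemma} applies in units of $H/2$. The cone is filled by the wedge (Corollary \ref{onepoint}) or by the sparse package (Proposition \ref{sparse}); if the lot has neither, no cone is split off. The remaining scroll is filled by the string (Corollary \ref{string}).

\emph{Step 2.} Now consider an arbitrary collection. Call a class \emph{dense} if it has at least $3K$ members. We assemble the dense classes into $K$-strings, starting from the smallest. If the next dense class has size $\rho$ and the current string has volume at least $K\rho^n$, we add the class to the string. Otherwise we close the string, and start a new one with this class. Since $\varrho^n\geq2/3$, each string has at least twice the volume of the previous one.

A string of volume $R^n$ has class sizes at most $(2K)^{-1/n}R$. So it fills the simplex of size $R$, by Step 1 with no sparse balls and no wedges. By Lemma \ref{cut}(c), we may replace every string but the last by a single ball of the same volume. These new balls have radii at most $K^{1/n}c/\varrho$. Together with the balls of the classes which are not dense, they form a $\Lambda$-sparse collection, as one sees by summing two geometric series. If $c$ is small, this collection has small volume, so a last string does exist, and Step 1 applies.
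\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{maincor}}
A nef class has nonnegative top self-intersection, so only one implication of the theorem needs proof. Take $c_n=c$.

We first show that balls of radii at most $c$ and total volume $L^n$ fill the system $H^0(X,kL)$. Choose a flag cut out by $d$ general members of $|L|$ and a point. Dividing by the equations and restricting, one step at a time, shows that the successive orders of vanishing $(a,\xi)$ of a section of $kL$ satisfy $0\leq\xi\leq(k-|a|)L^n$, cf.\ \cite[Example 3.1]{It2}. Rescaling the local coordinates degenerates the sections to their leading monomials. So it suffices to fill the simplex
\[
\{a_j\geq0,\ 0\leq\xi\leq(1-|a|)L^n\}.
\]
The hyperplanes $\xi=j(1-|a|)$ cut it into a row of $L^n$ unimodular simplices. Line up the balls and cut the list into portions of volume $1$, splitting at most one ball across each wall. Lemma \ref{cut} and Proposition \ref{projective} prove the claim.

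Next, let the $m_i\in(0,c)$ be rational, with $\sum m_i^n<L^n$. Add balls until the total volume is $L^n$. The evaluation map from $H^0(X,kL)$ to the union of the fat points has a kernel of dimension $o(k^n)$. By the equality of volumes, so does its cokernel, and this remains true when the added balls are discarded. Hence $D=L-\sum m_iE_i$ satisfies $h^1(kD)=o(k^n)$ for divisible $k$. Also $h^i(kD)=0$ for $i\geq2$ and large $k$, by Serre vanishing on $X$. Only countably many conditions on the points are involved, so at very general points this holds for all such $(m_i)$ at once.

We now use the criterion of de Fernex, K\"uronya and Lazarsfeld \cite[Theorem 4.1]{dFKL}. It says that $D$ is ample if, for some very ample $A$ and all small $t\geq0$, the higher cohomology of $k(D-tA)$ has dimension $o(k^n)$; rational $t$ suffice by continuity. Take for $A$ a multiple of $L-\epsilon\sum E_i$, with $\epsilon$ small. For small rational $t$, the class $D-tA$ is proportional to one of the classes just considered. So $D$ is ample, and Theorem \ref{main} follows by taking limits.

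For part (a) of Corollary \ref{maincor}, choose $t<1$ with $t^n\sum m_i^n=k^nL^n$. The class $D=kL-t\sum m_iE_i$ is nef, and
\[
D^{n-1}\cdot\Big(kL-\sum m_iE_i\Big)=k^nL^n(1-t^{-1})<0,
\]
so $kL-\sum m_iE_i$ is not effective. In (b), the class $kL-\sum(m_i+n-1)E_i$ is nef and big, and the assertion is Kawamata--Viehweg vanishing on the blowup. Both conclusions are open conditions on the points. For (c), apply the theorem in a neighborhood of $m_1=\dots=m_r=r^{-1/n}$. \qed

\begin{thebibliography}{dFKL}

\bibitem[AH]{AH} J. Alexander and A. Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. 140 (2000).

\bibitem[At]{At} M. F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. 7 (1957).

\bibitem[Bi]{Bi} P. Biran, \emph{A stability property of symplectic packing}, Invent. Math. 136 (1999).

\bibitem[Br]{Br} J. Bruce, \emph{A tropical viewpoint on the Nagata--Biran--Szemberg conjecture}, arXiv:2610.41931.

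\bibitem[BHO]{BHO} O. Buse, R. Hind and E. Opshtein, \emph{Packing stability for symplectic four-manifolds}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[CM]{CM} C. Ciliberto and R. Miranda, \emph{Degenerations of planar linear systems}, J. Reine Angew. Math. 501 (1998).

\bibitem[dFKL]{dFKL} T. de Fernex, A. K\"uronya and R. Lazarsfeld, \emph{Higher cohomology of divisors on a projective variety}, Math. Ann. 337 (2007).

\bibitem[Du]{Du} M. Dumnicki, \emph{Cutting diagram method for systems of plane curves with base points}, Ann. Polon. Math. 90 (2007).

\bibitem[Ev]{Ev} L. Evain, \emph{Computing limit linear series with infinitesimal methods}, Ann. Inst. Fourier 57 (2007).

\bibitem[It1]{It1} A. Ito, \emph{Seshadri constants via toric degenerations}, arXiv:1202.6664.

\bibitem[It2]{It2} A. Ito, \emph{Nagata's conjecture and multipoint Seshadri constants via Newton--Okounkov bodies}, arXiv:2612.12634.

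\bibitem[LU]{LU} A. Laface and L. Ugaglia, \emph{Maximal multipoint Seshadri constants and non-polyhedral nef cones}, arXiv:2612.07738.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[MS]{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).

\bibitem[O1]{O1} OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, github.com/openai/math, 2026.

\bibitem[O2]{O2} OpenAI, \emph{Maximal Seshadri constants on arbitrary polarized surfaces}, ibid.

\bibitem[O3]{O3} OpenAI, \emph{Maximal multipoint Seshadri constants in higher dimensions}, ibid.

\bibitem[O4]{O4} OpenAI, \emph{Symplectic ball packings in higher dimensions}, ibid.

\bibitem[PS]{PS} J. Pitman and R. P. Stanley, \emph{A polytope related to empirical distributions, plane trees, parking functions, and the associahedron}, Discrete Comput. Geom. 27 (2002).

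\bibitem[Te]{Te} J. Tevelev, \emph{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\bibitem[Za]{Za} A. Zahariuc, \emph{Elliptic surfaces and linear systems with fat points}, arXiv preprint, 2017.

\end{thebibliography}

\end{document}
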